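\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\GG}{\mathbb G}
\newcommand{\U}{\mathcal U}
\newcommand{\TT}{\mathcal T}
\newcommand{\Asm}{\mathbb A_{\rm sm}}
\newcommand{\HH}{\mathcal H_{\rm sm}(n-1,r,d)}
\newcommand{\sfA}{\mathsf A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
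\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title[Cyclic covers and finite linear groups]{The Chow ring of the stack of cyclic covers of a projective space and finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Chow ring, with $N-1$ inverted, of the moduli stack of smooth hypersurfaces of degree $N$ and of the stacks of uniform cyclic covers branched along them, in every dimension. At each prime not dividing $N-1$, including the torsion primes of $PGL_n$, it is the Chow ring of a finite group of Lie type.
\end{abstract}

\maketitle

\section{Introduction}

Totaro \cite{Tot} and Edidin--Graham \cite{EG} attached an integral Chow ring to every smooth quotient stack. Many of the moduli stacks for which this ring is known are built from smooth hypersurfaces in $\P^1$ or $\P^2$. They include $\mathcal M_2$ \cite{Vis1}, hyperelliptic curves and cyclic covers of the line \cite{EF,FV,DL}, plane cubics and quartics \cite{FVs,DFV}, and recently $\mathcal M_3$ \cite{Bis}. The usual method is to stratify the discriminant and push forward the cycles on each stratum. In higher dimension it meets two obstacles. Singular hypersurfaces admit no usable classification. Moreover the group involved is often not special, and the Chow ring of $BPGL_n$, described for prime $n$ in \cite{Pan,Vez,Vis2}, is unknown in general.

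Here we get around both obstacles, in every dimension and degree, at the cost of inverting one integer. Let $\HH$ be the stack of smooth uniform $\mu_r$-covers of $\P^{n-1}$ branched in degree $N=rd\geq 3$, over an algebraically closed field of characteristic zero. By Arsie and Vistoli \cite{AV},
$$
\HH=[\Asm/G],\qquad G=GL_n/\mu_d,
$$
where $\Asm$ is the space of smooth forms of degree $N$ in $n$ variables. The case $n=2$ is the one studied by Fulghesu and Viviani \cite{FV}. For $r=1$ we get the moduli stack $\mathcal M_{n,N}=[\P(\Asm)/PGL_n]$ of smooth hypersurfaces.

Let $p$ be a prime not dividing $N-1$. Choose a prime power $q>2$, with $q\equiv 1 \pmod d$, that generates the same closed subgroup of $\Z_p^\times$ as $1-N$. Our main result (Theorem \ref{main} and Corollary \ref{pgl}) gives isomorphisms of graded rings
\begin{equation}\label{intro1}
A^*(\HH)_{(p)}\cong \big(A^*_{GL_n(\F_q)/\mu_d}\big)_{(p)},\qquad
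A^*(\mathcal M_{n,N})_{(p)}\cong \big(A^*_{PGL_n(\F_q)}\big)_{(p)}.
\end{equation}
For example, the moduli stack of smooth quintic threefolds has the same $5$-local Chow ring as the group $PGL_5(\F_{11})$. We also show that a $p$-local class vanishes as soon as it vanishes on the automorphism group of one explicit cover, of Fermat or Klein type. Finally we find all the relations, in a form that does not depend on $p$:
\begin{equation}\label{intro2}
A^*(\HH)\left[\tfrac1{N-1}\right]=
\frac{A^*_G}{\sum_{s=1}^n\pi_{s*}\big(c_{ns}(\U_s^*\otimes\psi^{1-N}V)\cdot A^*_G(\Gr_s)\big)}\left[\tfrac1{N-1}\right].
\end{equation}
Here $V$ is the standard representation of $GL_n$, $\psi^{1-N}$ is an Adams operation, $\U_s$ is the tautological bundle on the Grassmannian $\Gr_s=\Gr(s,V)$, and $\pi_s$ is the map from $\Gr_s$ to a point.

We never stratify the discriminant. In Section \ref{red} we use the Gauss map and $K$-theory to compare $\Asm$ with the space $\E_q$ of finite homogeneous self-maps of $V$ of degree $q$. The $q^n$ fixed points of such a map do not form a vector space over $\F_q$. Still, in Section \ref{finite} we use them to split off the Chow ring of $GL_n(\F_q)/\mu_d$ from $A^*_G(\E_q)$. It remains to see that the complement is zero, and there are two cases.
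\begin{enumerate}
\item If $p\nmid d$ (Section \ref{coprime}), we can replace $G$ by $GL_n$ and argue with Chern classes. The ring \eqref{intro1} is then
$$
\Z_{(p)}[c_1,\dots,c_n]\big/\big\langle((1-N)^i-1)\,c_i\big\rangle_{1\le i\le n}.
$$
\item If $p\mid d$ (Section \ref{divides}), no generators of $A^*_G$ are known in general. We realize the projector onto the summand as a correspondence on a family of generalized Severi--Brauer varieties. This correspondence is invertible on geometric fibers, and Rost nilpotence finishes the proof.
\end{enumerate}

\begin{remark}
The description of $GL_n(\F_q)$ through the equation $\psi^qV=V$ is due to Quillen \cite{Qui}. Guillot \cite{Gui} and Brokemper \cite{Bro} computed Chow rings of $GL_n(\F_q)$ and of some other Chevalley groups. In the defining characteristic one can use Lang's theorem, as in \cite{Bro}; Sections \ref{finite}--\ref{divides} are a substitute for it in characteristic zero. The numbers $(1-N)^i-1$ already occur in work on automorphisms of smooth hypersurfaces \cite{Gor,GL}.
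\end{remark}

Section \ref{explicit} contains examples and discusses two limits of the result. First, when $p\mid\gcd(n,d)$, the answer is not a list of polynomial generators and relations. Such a list would also compute $A^*_{PGL_n}/p^j$ (Proposition \ref{recover}). Second, we do not determine the ring at the primes dividing $N-1$, where relations of a different kind appear (Remark \ref{bad}).

\section{Notations}

We work over an algebraically closed field $k$ of characteristic zero. We fix $n\ge2$ and $r,d\geq1$ with $N=rd\ge3$, and a prime $p$. \emph{Unless we say otherwise, all Chow groups are tensored with $\Z_{(p)}$.} We use \cite{EG} for equivariant intersection theory.

Put $\mu=\mu_d$. If a group $\Lambda$ contains $\mu$ as a central subgroup, we write $\ov\Lambda=\Lambda/\mu$; thus $G=\ov{GL_n}$. In a product of such groups, $\mu$ is embedded diagonally. For a smooth $G$-variety $W$ we put
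$$
\Rel(W)=\ker\big(A^*_G\to A^*_G(W)\big).
$$
If $W$ is open in a representation, then $A^*_G(W)=A^*_G/\Rel(W)$. This applies to $\Asm\subset{\rm Sym}^N(V^*)$.

\begin{theorem}[{\cite[Thm.~4.1]{AV}}]\label{AV}
The stack $\HH$ is isomorphic to $[\Asm/G]$.
\end{theorem}

For $r=1$ the center of $G$ acts simply transitively on the equations of a hypersurface, so this stack is $\mathcal M_{n,N}$.

\begin{definition}
An integer $u$ is \emph{admissible} if $|u|\ge2$, $p\nmid u$ and $u\equiv1\pmod d$. We write $u\sim u'$ if $u$ and $u'$ generate the same closed subgroup of $\Z_p^\times$. For admissible $u$, the group $\mu$ acts trivially on the virtual bundle $\U_s^*\otimes\psi^uV$, and we define the ideal
$$
I_u=\sum_{s=1}^n\pi_{s*}\big(c_{ns}(\U_s^*\otimes\psi^uV)\cdot A^*_G(\Gr_s)\big)\subset A^*_G.
$$
If moreover $u>0$, we let $\E_u\subset {\rm Sym}^u(V^*)\otimes V$ be the open set of homogeneous maps $F:V\to V$ of degree $u$ with $F^{-1}(0)=\{0\}$. The group $G$ acts on it by conjugation.
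\end{definition}

We will need Rost nilpotence in the following form.

\begin{theorem}[{\cite[Thm.~8.2]{CGM}}]\label{rost}
Let $X$ be a projective homogeneous variety under a semisimple group over a field. An integral correspondence in $A^{\dim X}(X\times X)$ that vanishes over some field extension is nilpotent under composition.
\end{theorem}

\section{First reductions}\label{red}

\subsection{Transfers}

Let $\ov Y$ be a smooth $G$-variety and $\partial$ an invariant simple normal crossings divisor. Put $Y=\ov Y\setminus\partial$ and $\TT=T_{\ov Y}(-\log\partial)$. Since $G$ is connected, each component $\partial_j$ is invariant. If $y$ is a local equation of $\partial_j$, the field $y\,\partial/\partial y$ defines a canonical nowhere vanishing section $\epsilon_j$ of $\TT|_{\partial_j}$, whose image in $T_{\ov Y}|_{\partial_j}$ is zero.

Our first transfer is Totaro's version of the Gottlieb transfer (see \cite[Section 2]{Vez}). Let $M\subset GL_n$ be generated by the diagonal torus and a Sylow $p$-subgroup of the group of permutation matrices.

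\begin{lemma}\label{gottlieb}
For smooth $G$-varieties $W$ there are $A^*_G(W)$-linear maps ${\rm tr}:A^*_{\ov M}(W)\to A^*_G(W)$ that send $1$ to $1$ and commute with proper push-forward.
\end{lemma}

\begin{proof}
Take $Y=GL_n/M$ and a projective $\ov Y$ as above. Extend $b\in A^*_{\ov M}(W)=A^*_G(W\times Y)$ to a class $\ov b$ on $W\times\ov Y$, and push $c_{\rm top}(\TT)\cdot\ov b$ forward to $W$. Because of the sections $\epsilon_j$, the result does not depend on $\ov b$. For $b=1$ it is the Euler characteristic of $Y$, which is the prime-to-$p$ part of $n!$. We divide by this number.
\end{proof}

We also need a variant for non-complete $\ov Y$, modelled on Dold's fixed point transfer \cite{Dol}. Let $W$ be a smooth $G$-variety and $v$ an invariant section of the pull-back of $\TT$ to $W\times\ov Y$. Let $Z$ be the locus where the image of $v$ in $T_{\ov Y}$ vanishes, and assume that $Z$ is proper over $W$. The localized top Chern class of $v$ (see \cite[\S14.1]{Ful}) gives a map $v^!:A_*^G(W\times\ov Y)\to A^G_*(Z)$.

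\begin{lemma}\label{transfer}
Let $\ov b\in A^i_G(\ov Y)$. The push-forward of $v^!(W\times\ov b)$ to $A^i_G(W)$ depends only on the restriction of $\ov b$ to $Y$.
\end{lemma}

\begin{proof}
We must show that $v^!(W\times c)=0$ for $c\in A^G_*(\partial_j)$. On $\mathbb A^1\times W\times\partial_j$ consider the section $(1-t)v+t\epsilon_j$. It has no zeros for $t=1$, and its image in $T_{\ov Y}$ is that of $(1-t)v$. So its zero locus lies in $\mathbb A^1\times Z$. Applying its localized top Chern class to $\mathbb A^1\times W\times c$, we get a class in $A^G_*(\mathbb A^1\times Z)$. This class restricts to $v^!(W\times c)$ at $t=0$ and to zero at $t=1$, and the two restrictions are equal.
\end{proof}

\subsection{Relations from $K$-theory}

Let $R=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}$ be the representation ring of $GL_n$, and let $\mm\subset R$ be the maximal ideal of elements of rank divisible by $p$. We say that a smooth $G$-variety $W$ satisfies $(*_u)$ if $\psi^ux=x$ in $K_0^{GL_n}(W)_\mm$ for all $x\in R$.

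\begin{lemma}\label{K}
Let $u$ and $u'$ be admissible.
\begin{itemize}
\item[(i)] If $p\nmid N-1$, then $\Asm$ satisfies $(*_{1-N})$. If $u>0$, then $\E_u$ satisfies $(*_u)$.
\item[(ii)] If $u\sim u'$, then $(*_u)$ implies $(*_{u'})$.
\item[(iii)] Suppose that $W$ satisfies $(*_u)$. Let $\mathcal F$ be a $GL_n$-equivariant vector bundle on $W$ on which $\mu$ acts by scalar multiplication. Then $c(\mathcal F^*\otimes\psi^uV)=c(\mathcal F^*\otimes V)$ in $A^*_G(W)$. Moreover $I_u\subset\Rel(W)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $L=\O_{\P(V)}(-1)$. On $\E_u\times\P(V)$ we have a nowhere vanishing map $L^u\to V$. On $\Asm\times\P(V)$ the differential of the universal form is a surjection $V\to L^{u}$, with $u=1-N$. In both cases $V-L^u$ is the class of a bundle of rank $n-1$, so $\lambda^n(V-L^u)=0$. Put $P(t)=\prod(t-x_i)$ and $P_u(t)=\prod(t-x_i^u)$. By the projective bundle theorem, we have shown that
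$$
P(t^u)=0\quad\text{in}\quad K_0^{GL_n}(W)_\mm[t]/(P(t)),
$$
where $W$ is $\E_u$ or $\Asm$. Also $P_u(t^u)=0$, since $P(t)$ divides it. The elements $1,t^u,\dots,t^{(n-1)u}$ form a basis of $R_\mm[t]/(P(t))$. Indeed, modulo $\mm$ this algebra is $\F_p[t]/(t-1)^n$, and $t^u-1$ generates its maximal ideal. As $P-P_u$ has degree less than $n$, its coefficients vanish in $K_0^{GL_n}(W)_\mm$. This gives $(*_u)$.

(ii) Let $J$ be the kernel of $R_\mm\to K_0^{GL_n}(W)_\mm$. The group $\Z_p^\times$ acts continuously by Adams operations on the completion $\widehat R=\Z_p[[x_1-1,\dots,x_n-1]]^{S_n}$. The elements $a$ such that $\psi^ax-x\in J\widehat R$ for all $x\in\widehat R$ form a closed subgroup. It contains $u$, hence $u'$. Finally $J\widehat R\cap R_\mm=J$.

(iii) Some $y\in R\setminus\mm$ kills $\psi^uV-V$ in $K_0^{GL_n}(W)$. This ring is graded by the characters of $\mu$, and $\psi^uV-V$ is homogeneous. So we may take $y$ homogeneous. After multiplying it by its dual, we may take it in the representation ring of $G$. Then $y$ kills $z=\mathcal F^*\otimes(\psi^uV-V)$ in $K_0^G(W)$. On a mixed quotient of $W$, the element $y-{\rm rk}\,y$ is nilpotent, so there $z$ is killed by an integer $m$ prime to $p$. Thus $c(z)^m=1$, which forces $c(z)=1$.

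For the last assertion, apply this to $\U_s$ on $W\times\Gr_s$. There we get $c_{ns}(\U_s^*\otimes\psi^uV)=c_{ns}(\U_s^*\otimes V)=0$, because $\U_s^*\otimes V$ has a nowhere vanishing section.
\end{proof}

\begin{proposition}\label{ideal}
Let $u$ be admissible.
\begin{itemize}
\item[(i)] We have $I_u=I_{u'}$ for every admissible $u'\sim u$.
\item[(ii)] If $u>0$, then $\Rel(\E_u)=I_u$.
\item[(iii)] If $d=1$, then $I_u=\langle(u^i-1)c_i\rangle_{1\le i\le n}$, where $c_i=c_i(V)$.
\end{itemize}
\end{proposition}

\begin{proof}
Raising the nonzero entries to the power $u$ is an endomorphism of $M$. Let $V^{(u)}$ be the pull-back of $V$ along it. A permutation of $p$-power order has the same fixed points as its $u$-th power. Comparing characters, we see that $V^{(u)}=\psi^uV$ in the representation ring of $M$. Hence the $G$-variety
$$
W_u=GL_n\times^M{\rm Isom}(V,V^{(u)})
$$
satisfies $(*_u)$. By Lemma \ref{K}, $I_{u'}\subset\Rel(W_u)$ for all admissible $u'\sim u$.

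We claim that $\Rel(W_u)\subset I_u$. The pairs $(U,g)\in\Gr_s\times\Hom(V,V^{(u)})$ with $g|_U=0$ form a subbundle over $\Gr_s$, of class $c_{ns}(\U_s^*\otimes V^{(u)})$. It is proper over $\Hom(V,V^{(u)})$, and it maps isomorphically over the stratum where the kernel has dimension $s$. By excision, the restriction to $\ov M$ of any $a\in\Rel(W_u)$ has the form
$$
\sum_{s=1}^n\pi_{s*}\big(c_{ns}(\U_s^*\otimes\psi^uV)\cdot b_s\big),\qquad b_s\in A^*_{\ov M}(\Gr_s).
$$
Applying the transfer of Lemma \ref{gottlieb}, we get $a\in I_u$. So $I_{u'}\subset\Rel(W_u)=I_u$, and (i) follows by symmetry.

For $u>0$, the coordinatewise power map $\phi_u:V\to V^{(u)}$ is $M$-equivariant. So $g\mapsto g^{-1}\circ\phi_u$ induces a $G$-map $W_u\to\E_u$, and $\Rel(\E_u)\subset\Rel(W_u)=I_u$. Lemma \ref{K} gives the other inclusion in (ii).

Let $d=1$, and recall that $c_i(\psi^uV)=u^ic_i$. Lemma \ref{K}(iii) with $\mathcal F$ trivial shows that $(u^i-1)c_i\in\Rel(W_u)=I_u$. Conversely, modulo these classes $c_{ns}(\U_s^*\otimes\psi^uV)\equiv c_{ns}(\U_s^*\otimes V)=0$. This proves (iii).
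\end{proof}

\section{The finite group}\label{finite}

In this section and the next two, $q>2$ is an admissible prime power.

\subsection{Monomial subgroups}

Fix an embedding $\ov\F_q^\times\subset k^\times$; it identifies $\mu$ with a subgroup of $\F_q^\times$. Let $e$ be the order of $q$ modulo $p$ if $p$ is odd, and modulo $4$ if $p=2$. For $1\le m\le n$, let $w_m$ be the $m\times m$ matrix of a product of $\lfloor m/e\rfloor$ disjoint $e$-cycles. The map $F_m=w_m\circ\phi_q:\mathbb A^m\to\mathbb A^m$ is defined over $\Z$. Its fixed points in $\ov\F_q^m$ form an $\F_q$-structure $U_m$, and we put $\Gamma_m=GL(U_m)\cong GL_m(\F_q)$.

The set $\Hom(U_m,U_n)$ consists of the $n\times m$ matrices $x$ over $\ov\F_q$ with
\begin{equation}\label{frob}
w_n\,x^{(q)}=x\,w_m,
\end{equation}
where $x^{(q)}$ is the entrywise power. These equations say that each entry is the $q$-th power of another specified entry, and they imply $x^{(q^e)}=x$. So their solutions over $k$ correspond bijectively to their solutions over $\ov\F_q$. In the same way, the group $H_m$ of monomial matrices in $\Gamma_m$ is also a subgroup of $GL_m(k)$. The bijection is $H_n\times H_m$-equivariant, because multiplying by a monomial matrix involves no addition.

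The index $[\Gamma_m:H_m]$ is prime to $p$. Indeed, if $m=ae+b$ with $0\le b<e$, then
$$
|H_m|=(q^e-1)^a(q-1)^b\,e^a\,a!\,b!.
$$
This has the same $p$-adic valuation as $\prod_{i\le m}(q^i-1)$: we have $v_p(q^{je}-1)=v_p(q^e-1)+v_p(j)$, while for $e\nmid i$ the valuation of $q^i-1$ is $0$ if $p$ is odd and $1$ if $p=2$.

Put $\Gamma=\Gamma_n$. Let $S\subset H_n$ be generated by $\mu$, the diagonal matrices of $p$-power order in $H_n$, and a Sylow $p$-subgroup of the centralizer of $w_n$ in $S_n$. Then $\ov S$ is a Sylow $p$-subgroup of $\ov\Gamma$, so the restriction $A^*_{\ov\Gamma}\to A^*_{\ov S}$ is injective.

\begin{lemma}\label{rho}
There is a unique ring homomorphism $\rho:A^*_G\to A^*_{\ov\Gamma}$ such that $\rho(a)|_{\ov S}=a|_{\ov S}$. It factors through a map $\ov\rho:A^*_G(\E_q)\to A^*_{\ov\Gamma}$.
\end{lemma}

\begin{proof}
The character of $S$ on $V$ is the Brauer character of $U_n$, so it is invariant under conjugation in $\Gamma$. Hence, for $\gamma\in\Gamma$, the two embeddings of $S\cap\gamma S\gamma^{-1}$ into $GL_n(k)$ are conjugate. By the double coset formula, $\rho(a)=[\Gamma:S]^{-1}\cores(a|_{\ov S})$ restricts to $a|_{\ov S}$. Uniqueness and multiplicativity follow from the injectivity of restriction. So does the last assertion, because $S$ fixes $F_n\in\E_q$.
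\end{proof}

\begin{lemma}\label{indep}
Take $d=1$. The classes $\rho(c_i)$ with $p\mid q^i-1$ are algebraically independent in $A^*_\Gamma/p$.
\end{lemma}

\begin{proof}
Let $e_0$ be the order of $q$ modulo $p$, and $a=\lfloor n/e_0\rfloor$. Restrict to the subgroup $(\Z/p)^a\subset(\F_{q^{e_0}}^\times)^a\subset\Gamma$, whose Chow ring modulo $p$ is $\F_p[y_1,\dots,y_a]$. The nonzero Chern roots are the $q^jy_i$ with $0\le j<e_0$. So $c_{e_0},\dots,c_{ae_0}$ restrict, up to sign, to the elementary symmetric functions of the $y_i^{e_0}$.
\end{proof}

\subsection{A section of $\ov\rho$}

This subsection is devoted to the following statement.

\begin{proposition}\label{section}
There is a graded $\Z_{(p)}$-linear map $\Theta:A^*_{\ov\Gamma}\to A^*_G(\E_q)$ such that $\ov\rho\circ\Theta$ is the identity.
\end{proposition}

The construction imitates the free part of the equivariant degree in topology (see \cite{tD}). Let $\Omega$ be a smooth scheme with a left action of $\Lambda'$ and a commuting free right action of a finite group $\Lambda$, and suppose that the two actions of $\mu$ agree. The morphism
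$$
[(\Omega/\Lambda)/\ov{\Lambda'}]=[\Omega/((\Lambda'\times\Lambda)/\mu)]\longrightarrow B\ov\Lambda
$$
gives a pull-back
\begin{equation}\label{pull}
A^*_{\ov\Lambda}\longrightarrow A^*_{\ov{\Lambda'}}(\Omega/\Lambda).
\end{equation}
If $\Omega$ is finite, we compose it with the push-forward to a point and get a map $[\Omega]:A^*_{\ov\Lambda}\to A^*_{\ov{\Lambda'}}$. This map is additive in $\Omega$, and base change gives $[\Omega'\times_{\Lambda'}\Omega]=[\Omega']\circ[\Omega]$.

Fix $m\le n$. Let $\M$ be the space of $n\times m$ matrices over $k$, with $GL_n$ acting on the left and $H=H_m$ on the right. Let $Y\subset\M/H$ be the open set of free orbits, and let $\fa$ be the ideal of its complement.

\begin{lemma}\label{resolution}
There is a $G$-equivariant projective resolution $\ov Y\to\M/H$, an isomorphism over $Y$, such that $\partial=\ov Y\setminus Y$ is a simple normal crossings divisor and the following hold for every $H$-invariant vector field $v$ on $\M$.
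\begin{itemize}
\item[(i)] The field $v$ lifts to a section of $\TT=T_{\ov Y}(-\log\partial)$.
\item[(ii)] If $v(x)\ne0$, then the lift has no zero above $x$ as a section of $T_{\ov Y}$.
\item[(iii)] Suppose that $x$ has nontrivial stabilizer, $v(x)=0$, and the linear part of $v$ at $x$ is the identity. Then the lift has no zero above $x$ as a section of $\TT$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the canonical resolution of $\M/H$, followed by the canonical principalization of $\fa$ (\cite{BM}, \cite[Thms.~3.35, 3.36]{Kol}). This is a $G$-equivariant sequence of blow-ups that does not change $Y$, and $\fa\O_{\ov Y}$ is the ideal of a divisor with simple normal crossings support $\partial$. Over $\mathbb C$, its centers are preserved by all local analytic isomorphisms that preserve $\fa$.

(i) The construction is defined over $\ov{\mathbb Q}$ and the assertion is linear in $v$, so we may assume $k=\mathbb C$. The local flow of $v$ commutes with $H$. It therefore acts on $\M/H$, preserving $\fa$ and each successive center. So $v$ lifts through each blow-up, and the final lift is tangent to $\partial$.

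(ii) Choose a polynomial $g$ such that $v(g)=1$ on the orbit of $x$, and average it over $H$. We get a function on $\M/H$ whose derivative along $v$ is nonzero at $x$.

(iii) Let $\mathfrak n$ be the ideal of the image of $x$ in $\M/H$. The derivation $v$ acts on $\mm_x^i/\mm_x^{i+1}$ as multiplication by $i$. The space $\fa/\mathfrak n\fa$ is a subquotient of $\mm_x/\mm_x^j$ for large $j$, so $v$ acts invertibly on it. Thus $\fa=v(\fa)+\mathfrak n\fa$. Suppose that the lift vanishes in $\TT$ at a point $y$ above $x$. Since $\fa\O_y$ is generated by a monomial in local equations of $\partial$, we get $v(\fa\O_y)\subset\mm_y\fa\O_y$. Then $\fa\O_y\subset\mm_y\fa\O_y$, which is impossible.
\end{proof}

Let $\Omega_m\subset\Hom(U_m,U_n)$ be the set of elements with trivial stabilizer in $H_m$.

\begin{lemma}\label{theta}
There is a graded linear map $\theta_m:A^*_{\ov{H_m}}\to A^*_G(\E_q)$ with $\ov\rho\circ\theta_m=[\Omega_m]$.
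\end{lemma}

\begin{proof}
For $F\in\E_q$ and $x\in\M$, let $F(x)$ be the matrix obtained by applying $F$ to each column. Consider the vector field
$$
v_F(x)=F(x)\,w_m^{-1}-x.
$$
For $h\in H$ we have $F(xh)=F(x)h^{(q)}$ and $h^{(q)}w_m^{-1}=w_m^{-1}h$, so $v_F$ is $H$-invariant. It depends affine-linearly and $GL_n$-equivariantly on $F$. By Lemma \ref{resolution}(i), we get an invariant section of $\TT$ on $\E_q\times\ov Y$. The leading term of $v_F$ vanishes only at the origin, so the zero scheme of the family in $\E_q\times\M$ is finite over $\E_q$. By Lemma \ref{resolution}(ii), we can apply Lemma \ref{transfer}. Define $\theta_m$ as the composite of the resulting map $A^*_G(Y)\to A^*_G(\E_q)$ with the pull-back $A^*_{\ov H}\to A^*_G(Y)$ of \eqref{pull}.

It suffices to check the formula after restriction to $\ov S$. Let $b\in A^*_{\ov H}$, and let $\ov b$ extend its pull-back to $\ov Y$. Localized Chern classes commute with restriction to the point $F_n$. So $\ov\rho\,\theta_m(b)|_{\ov S}$ is the push-forward to a point of $v^!(\ov b)$, where $v=v_{F_n}$. The zeros of $v$ on $\M$ are the solutions of \eqref{frob}. There are $q^{nm}$ of them, so they are all simple by B\'ezout's theorem. Those with trivial stabilizer give the reduced subscheme $\Omega_m/H\subset Y$, which contributes exactly $[\Omega_m](b)|_{\ov S}$.

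Let $\Sigma$ be the set of the remaining zeros, and let $\ov Y_\Sigma\subset\ov Y$ be the preimage of $\Sigma/H$. We show that the component of $v^!(\ov b)$ on $\ov Y_\Sigma$ is zero. By interpolation and averaging, there is an $S\times H$-invariant vector field $v'$ on $\M$ that vanishes at each point of $\Sigma$ with linear part the identity. The points of $\Sigma$ are simple zeros of $v_t=(1-t)v+tv'$ for $t$ in an open set $C\subset\mathbb A^1$ containing $0$ and $1$. So $C\times\Sigma$ is open and closed in the zero scheme of $v_t$ on $C\times\M$, and $v_t^!(C\times\ov b)$ has a component in $A_*^{\ov S}(C\times\ov Y_\Sigma)$. Every class in this group is pulled back from $\ov Y_\Sigma$, so its restrictions at $0$ and $1$ agree. At $t=1$ we get zero by Lemma \ref{resolution}(iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{section}]
Let $\Omega_{m,j}$ be the set of surjections $U_m\to U_j$ with trivial stabilizer in $H_m$. Since $q>2$, the zero map is not in $\Omega_m$. Factoring a linear map through its image gives
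$$
\Omega_m=\coprod_{j=1}^m\Inj(U_j,U_n)\times_{\Gamma_j}\Omega_{m,j},
$$
where $\Inj$ denotes the injective linear maps. Here $\Omega_{m,m}=\Gamma_m$, and $[\Omega_{m,m}]$ is the corestriction from $\ov{H_m}$ to $\ov{\Gamma_m}$. Define $\Theta_m:A^*_{\ov{\Gamma_m}}\to A^*_G(\E_q)$ recursively by
$$
\Theta_m=\frac1{[\Gamma_m:H_m]}\Big(\theta_m-\sum_{j<m}\Theta_j\circ[\Omega_{m,j}]\Big)\circ\res^{\ov{\Gamma_m}}_{\ov{H_m}}.
$$
By Lemma \ref{theta} and induction, $\ov\rho\circ\Theta_m=[\Inj(U_m,U_n)]$. For $m=n$ this is the identity, and we take $\Theta=\Theta_n$.
\end{proof}

\section{$p$ prime to $d$}\label{coprime}

In this case the subgroup $\mu$ plays no role, by the following standard fact.

\begin{lemma}\label{gerbe}
If $p\nmid d$, then $A^*_G(W)\to A^*_{GL_n}(W)$ is an isomorphism for every smooth $G$-variety $W$.
\end{lemma}

\begin{proof}
Let $\P=\P(V^{\oplus l})$, of dimension $c$, and let $h=c_1(\O(d))\in A^1_G(\P)$. The variety $(V^{\oplus l}\setminus0)/\mu$ is the $\mathbb G_m$-bundle of $\O(-d)$. So $A^*_{GL_n}(W)$ agrees with $A^*_G(W\times\P)/(h)$ in degrees at most $c$. It is thus enough to show that $1,h,\dots,h^c$ is a basis of $A^*_G(W\times\P)$ over $A^*_G(W)$.

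On mixed quotients, $W\times\P\to W$ becomes a Severi--Brauer scheme whose class is killed by $d$. Each fiber splits over an extension of degree prime to $p$, so its $p$-local Chow ring is generated by $h$. By noetherian induction on the base, our elements generate. They are independent, because the push-forward of $h^j$ is zero for $j<c$ and a unit for $j=c$.
\end{proof}

\begin{proposition}\label{inj1}
If $p\nmid d$, then $\ov\rho$ is injective.
\end{proposition}

\begin{proof}
By Lemma \ref{gerbe} we may take $d=1$. By Proposition \ref{ideal}, $A^*_G(\E_q)/p$ is the polynomial ring on the $c_i$ with $p\mid q^i-1$. So $\ov\rho$ is injective modulo $p$ by Lemma \ref{indep}. Its kernel is a direct summand by Proposition \ref{section}, and it is finitely generated in each degree. By Nakayama's lemma it is zero.
\end{proof}

\section{$p$ dividing $d$}\label{divides}

We now turn to the main case.

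\begin{proposition}\label{inj2}
If $p\mid d$, then $\ov\rho$ is injective.
\end{proposition}

\subsection{Adding a parameter}

Let $GL_n'$ be a second copy of $GL_n$, with standard representation $V'$, and put $G'=GL'_n/\mu$. For a smooth $\ov\Lambda$-variety $W$ and a smooth $G'$-variety $T$, set
$$
\sfA_\Lambda(W;T)=A^*_{(\Lambda\times GL'_n)/\mu}(W\times T),\qquad \sfA_\Lambda(T)=\sfA_\Lambda({\rm pt};T).
$$
The constructions of $\rho$, $\ov\rho$ and $\Theta$, and the proof that $\ov\rho\,\Theta$ is the identity, remain valid when each $A^*_{\ov\Lambda}(W)$ is replaced by $\sfA_\Lambda(W;T)$. Indeed, we multiply all varieties by $T$, and we let $(\Lambda\times GL_n')/\mu$ act on the old varieties and vector fields through $\ov\Lambda$. The map \eqref{pull} becomes the pull-back along
$$
[(\Omega\times T)/((\Lambda'\times\Lambda\times GL_n')/\mu)]\longrightarrow[T/((\Lambda\times GL_n')/\mu)].
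$$

The maps so obtained commute with flat pull-back and proper push-forward in $T$, and with multiplication by $A^*_{G'}(T)$. This is clear for pull-backs and finite push-forwards. For $\theta_m$ it holds because each of these operations commutes with $v^!$ and carries an extension $\ov b$ of a class to an extension of its image.

\subsection{Correspondences on Grassmannians}

Let $\GG=\Gr(n,V'^{\oplus l})$, a $G'$-variety of dimension $g=n^2(l-1)$. A class $\xi\in A^g_{G'}(\GG\times\GG)$ acts on $A^*_{G'}(\GG)$ by $\xi(b)={\rm pr}_{1*}(\xi\cdot{\rm pr}_2^*b)$.

\begin{lemma}\label{nilp}
Suppose that the image of $\xi$ in $A^g(\GG\times\GG)$ is congruent to the diagonal modulo $p$. Then every $b\in A^*_{G'}(\GG)$ is a $\Z_{(p)}$-linear combination of the classes $\xi^m(b)$ with $m\ge1$.
\end{lemma}

\begin{proof}
The ring $A^g(\GG\times\GG)$ is the ring of graded endomorphisms of the free module $A^*(\GG)$. Let $f$ be the characteristic polynomial of $\xi$ on this module. Then $f(0)$ is a unit, and $\eta=f(\xi)$ has zero non-equivariant image. It suffices to show that some power of $\eta$ kills $b$. Multiplying by an integer prime to $p$, we may assume that $\eta$ is integral.

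Pass to a mixed quotient $\GG_B\to B$, where $B$ is a smooth variety approximating $BG'$. For a point $y\in B$, the fiber $\GG_y$ is a generalized Severi--Brauer variety over $k(y)$. Over an algebraic closure of $k(y)$, the correspondence $\eta_y$ is the base change of the non-equivariant image of $\eta$, hence zero. By Theorem \ref{rost}, $\eta_y$ is nilpotent.

Let $B'\subset B$ be closed. The refined intersection product gives an action of $\eta$ on $A_*(\GG_{B'})$, compatible with inclusions of closed subsets and with restriction to the generic points of $B'$. So a power of $\eta$ carries any class on $\GG_{B'}$ to a class supported over a nowhere dense closed subset of $B'$. We conclude by induction on $\dim B'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inj2}]
Write $\sfA(T)=\sfA_{GL_n}(T)$, and let $\iota:\sfA(T)\to\sfA_{GL_n}(\E_q;T)$ be the pull-back. It is surjective, and $\rho=\ov\rho\,\iota$. We will prove that
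\begin{equation}\label{claim}
a\in\sfA({\rm pt}),\quad \rho(a)=0\quad\Longrightarrow\quad\iota(a)=0.
\end{equation}
This suffices. Given a class of $A^*_G$ that vanishes on $\ov S$, we pull it back to $(GL_n\times GL'_n)/\mu$, apply \eqref{claim}, and restrict to the diagonal copy of $G$.

Let $a$ be homogeneous, and choose $l\geq 2$ with $\deg a\le n(l-1)$. We have
$$
[(\GG\times T)/G']=[(\Inj(V,V'^{\oplus l})\times T)/((GL_n\times GL_n')/\mu)].
$$
This gives a restriction $j^*:\sfA(T)\to A^*_{G'}(\GG\times T)$, which is bijective in degrees at most $n(l-1)$. For $\eta\in\sfA(\GG)$ of degree $g$ and $b\in\sfA({\rm pt})$, define
$$
\eta*b={\rm pr}_*(\eta\cdot j^*b)\in\sfA({\rm pt}).
$$
Here $j^*b\in A^*_{G'}(\GG)$ is a class on the parameter variety, and ${\rm pr}$ maps that variety to a point. Then $j^*(\eta*b)$ is the image of $j^*b$ under the correspondence $j^*\eta$.

Let $\mathcal Q$ be the quotient bundle on $\GG$, and put $\delta=c_g(V^*\otimes\mathcal Q)\in\sfA(\GG)$. The class $j^*\delta$ is the diagonal, so $\delta*b=b$ for every $b$ of the same degree as $a$. Since $\iota$ is surjective, we can choose $\xi\in\sfA(\GG)$ of degree $g$ with
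$$
\iota(\xi)=\Theta\rho(\delta).
$$
The maps $\iota$, $\rho$ and $\Theta$ commute with the operations in the parameter. Hence, for $b$ of the same degree as $a$,
\begin{equation}\label{key}
\iota(\xi*b)={\rm pr}_*\big(\Theta\rho(\delta)\cdot j^*b\big)=\Theta\rho(\delta*b)=\Theta\rho(b).
\end{equation}
In particular, if $\rho(b)=0$ then $\xi*b\in\ker\iota\subset\ker\rho$. So all the classes $\xi*a,\ \xi*(\xi*a),\dots$ lie in $\ker\iota$.

It remains to check that $j^*\xi$ satisfies the hypothesis of Lemma \ref{nilp}, for then $a$ is a combination of these classes. We have $\rho(\xi)=\ov\rho\,\Theta\rho(\delta)=\rho(\delta)$. Pull this equality back along $G'\times\GG\to\GG$, and note that
$$
\sfA_\Lambda(G'\times\GG)=A^*_\Lambda\otimes A^*(\GG),
$$
where $\mu$ is no longer divided out. Here $\rho$ is the map $A^*_{GL_n}\to A^*_\Gamma$ of Lemma \ref{indep}, tensored with the identity. Since $p\mid d$ and $d\mid q-1$, that lemma says that this map is injective modulo $p$. So $\xi\equiv\delta\pmod p$ in $A^*_{GL_n}\otimes A^*(\GG)$. Applying $j^*$, we find that the non-equivariant image of $j^*\xi$ is the diagonal modulo $p$.
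\end{proof}

\subsection{Conclusion}

We drop the assumption $p\mid d$. Propositions \ref{ideal}(ii), \ref{section}, \ref{inj1} and \ref{inj2} together give the following.

\begin{theorem}\label{lang}
For every admissible prime power $q>2$, the map $\rho$ induces ring isomorphisms
$$
A^*_G/I_q=A^*_G(\E_q)\cong A^*_{GL_n(\F_q)/\mu_d}.
$$
\end{theorem}

We can now return to cyclic covers.

\begin{theorem}\label{main}
Let $p\nmid N-1$. There exist admissible prime powers $q>2$ with $q\sim1-N$, and for each of them
$$
A^*(\HH)=A^*_G/I_{1-N}\cong A^*_{GL_n(\F_q)/\mu_d}.
$$
This ring injects into the Chow ring of the stabilizer in $G$ of the smooth form
$$
f=\sum_{i=1}^n x_i^{N-1}x_{w(i)},\qquad w=w_n.
$$
\end{theorem}

\begin{proof}
By Dirichlet's theorem, for every $s$ there is a prime $q>2$ with $q\equiv1-N\pmod{dp^s}$. The closed subgroup generated by $1-N$ is open in $\Z_p^\times$, and so is its set of topological generators. Thus $q\sim1-N$ for large $s$. The numbers $e$ and $v_p(q^e-1)$ depend only on this subgroup, so we may also assume $s\ge v_p(q^e-1)$. By Theorem \ref{lang} and Proposition \ref{ideal}(i), it is enough to treat this one value of $q$.

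We check that $f$ is smooth. Put $m_i=x_i^{N-1}x_{w(i)}$. At a critical point of $f$, the equations $x_j\,\partial f/\partial x_j=0$ give $m_i=(1-N)m_{w(i)}$. Since $|1-N|\ge2$, all the $m_i$ vanish. As $N\ge3$, so do all the $x_i^{N-2}x_{w(i)}$. Then $\partial f/\partial x_{w(i)}=x_i^{N-1}$, and $x=0$.

Next, $S$ fixes $f$. This is clear for $\mu$ and for the permutations commuting with $w$. A diagonal matrix $t\in H_n$ of $p$-power order is killed by $p^s$. So it satisfies $t_{w(i)}=t_i^q=t_i^{1-N}$, and it fixes each $m_i$. Therefore
$$
I_{1-N}\subset\Rel(\Asm)\subset\ker\big(A^*_G\to A^*_{\ov S}\big)=I_q=I_{1-N}.
$$
The first inclusion is Lemma \ref{K}, and the two equalities come from Theorem \ref{lang} and Proposition \ref{ideal}(i). With Theorem \ref{AV}, this proves all the assertions.
\end{proof}

The ideal $I_{1-N}$ is defined integrally and without reference to $p$. Letting $p$ vary, we obtain the presentation \eqref{intro2}.

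\begin{corollary}\label{pgl}
Let $\mathcal X$ be either $\mathcal M_{n,N}$, with $u=1-N$, or the moduli stack of endomorphisms of $\P^{n-1}$ of algebraic degree $u\ge2$ up to conjugation. Suppose that $p\nmid u$, and let $q>2$ be a prime power with $q\equiv1\pmod{u-1}$ and $q\sim u$. Then $A^*(\mathcal X)\cong A^*_{PGL_n(\F_q)}$.
\end{corollary}

\begin{proof}
Take $d=|u-1|$, so that $\mathcal X$ is $[\Asm/G]$ or $[\E_u/G]$. Its Chow ring is $A^*_G/I_u\cong A^*_{\ov\Gamma}$, by Theorem \ref{main} or by Proposition \ref{ideal} and Theorem \ref{lang}. As $v_p(q-1)=v_p(u-1)$, the kernel $\F_q^\times/\mu$ of $\ov\Gamma\to PGL_n(\F_q)$ is central of order prime to $p$. The two groups then have the same Sylow $p$-subgroup and the same fusion, hence the same $p$-local Chow ring.
\end{proof}

\section{Some explicit computations}\label{explicit}

\subsection{Examples}

Lemma \ref{gerbe} replaces $G$ by $GL_n$ when $p\nmid d$. Theorem \ref{main}, with $(r,d)$ replaced by $(N,1)$, and Proposition \ref{ideal}(iii) then give the following.

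\begin{corollary}
If $p\nmid d(N-1)$, then
$$
A^*(\HH)\cong\Z_{(p)}[c_1,\dots,c_n]\big/\big\langle((1-N)^i-1)\,c_i\big\rangle_{1\le i\le n}.
$$
\end{corollary}

For $\mathcal M_2=\mathcal H_{\rm sm}(1,2,3)$ and $p=2$ this is $\Z_{(2)}[c_1,c_2]/\langle2c_1,8c_2\rangle$, in agreement with \cite{Vis1}.

Now let $p\mid N$, with $4\mid N$ if $p=2$. Then $e=1$, and $f$ is the Fermat form. Thus $A^*(\mathcal M_{n,N})$ embeds in the Chow ring of $(\mu_N^n/\mu_N)\rtimes S_n$. In the following cases $p$ also divides $n$:
$$
\begin{array}{l|c|c}
\text{smooth hypersurfaces}&p&\text{finite group}\\ \hline
\text{quartic surfaces}&2&PGL_4(\F_5)\\
\text{quintic threefolds}&5&PGL_5(\F_{11})\\
\text{cubic fourfolds}&3&PGL_6(\F_4)\\
\text{octic sixfolds}&2&PGL_8(\F_9)
\end{array}
$$

\begin{remark}
Let $n=p=2$ and let $d$ be even, so that $G=\mathbb G_m\times PGL_2$. In the notation of \cite{FV}, the relation $c_4(V^*\otimes\psi^{1-N}V)$ restricts to $r^4c_1^4$ on $\mathbb G_m$. For odd $r$, the ring stated in \cite[Thm.~5.9]{FV} is $\F_2[c_1]/(c_1^{N+1})$ modulo $\langle2,c_2,c_3\rangle$, so it lacks this relation. The cause is the gap in \cite[Lemma~5.6]{FV} found by Pirisi and discussed in \cite{DL}, where the answer for $r=2$ is confirmed.
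\end{remark}

\subsection{The classifying space of $PGL_n$}

Let $r=1$ and $n\mid N$. Then $A\mapsto(\det(A)^{N/n},[A])$ identifies $G$ with $\mathbb G_m\times PGL_n$. Let $\tau$ be the first Chern class of the first factor.

\begin{proposition}\label{recover}
For every $j\ge1$ there is $m\ge1$ such that, whenever $np^m\mid N$,
$$
A^*(\mathcal M_{n,N})/\langle p^j,\tau\rangle\cong A^*_{PGL_n}/p^j.
$$
\end{proposition}

\begin{proof}
Setting $\tau=0$ amounts to restricting to $PGL_n=SL_n/\mu_n$. By Theorem \ref{main}, it suffices to show that $c_{ns}(\U_s^*\otimes\psi^{1-N}V)$ is divisible by $p^j$ in $A^*_{PGL_n}(\Gr_s)$, for each $s$.

The class $z=\U_s^*\otimes(\psi^{1-N}V-V)$ lies in $K_0^{PGL_n}(\Gr_s)$, the representation ring of a Levi subgroup. Its character is a sum of terms $(x_a/x_b)\big((x_a^n)^{-N/n}-1\big)$. As $m\to\infty$, it tends to zero in the topology defined by $p$ and the augmentation ideal of the maximal torus. By the Artin--Rees lemma, the same holds for the Levi subgroup. So, on a fixed mixed quotient, $z$ becomes divisible by arbitrarily high powers of $p$. For large $m$ we get $c(z)\equiv1\pmod{p^j}$ in degrees at most $n^2$. Since $c_{ns}(\U_s^*\otimes V)=0$, we are done.
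\end{proof}

\begin{remark}\label{bad}
Suppose that $p\mid N-1$ and $n\ge3$. By Lemma \ref{gerbe} we can work with $GL_n$. The relations obtained by marking one singular point, computed in \cite{FVs}, are push-forwards of multiples of $c_n(V^*\otimes\O(N-1))$ from $\P(V)$. They lie in $\langle p,c_n\rangle$, so they vanish modulo $p$ on the diagonal subgroup $E=\{1\}\times\mu_p^{n-1}$.

These relations never suffice. Every $E$-invariant form is divisible by $x_1$, hence singular. The torus-equivariant class of the space of $E$-invariant forms is therefore a relation. It is a product of weights that are nontrivial on $E$, so it is nonzero in $A^*_E/p$. Since the relations for the torus are generated by those for $GL_n$, some relation for $GL_n$ lies outside $\langle p,c_n\rangle$. For plane cubics and quartics the additional relations are found in \cite{FVs,DFV}. We do not know them in general.
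\end{remark}

\end{document}
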